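\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\p}[2]{\langle #1,#2\rangle}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title[Moduli of sheaves on K3 surfaces for arbitrary polarizations]{Normality, irreducibility and singularities of moduli spaces of sheaves on K3 surfaces for arbitrary polarizations}
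\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-empty moduli space of twisted Gieseker semistable torsion-free sheaves on a complex projective K3 surface is reduced, irreducible and normal. There is no hypothesis on the Mukai vector, the polarization or the twist. The same holds for every Bridgeland stability condition in the distinguished component. After a fixed sum of spherical objects is removed, the moduli space is a point, a symmetric power of a K3 surface with rational double points, or a moduli space whose general point is stable. We decide when a symplectic resolution exists and, in the last case, determine the ADE singularities in codimension two when the dimension is at least $12$. The local ingredient is a proof that all Nakajima quiver schemes are reduced.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$. Let $X$ be a projective K3 surface, and let $\p{\ }{\ }$ be the Mukai pairing on $H^*(X,\Z)_{alg}$. We write $x^2=\p xx$. For an ample divisor $H$ and a rational class $w$ of positive rank, $\overline M^w_H(v)$ denotes the moduli scheme of $w$-twisted semistable sheaves with Mukai vector $v$ \cite{MW}. Moduli spaces always carry their natural scheme structure, which is not assumed to be reduced.

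\subsection{Known results}
Let $v$ be primitive and isotropic of positive rank. Onishi and Yoshioka \cite{OY}, extending work of Abe, proved three statements about the particular twist $w=v$:
\begin{enumerate}
\item $\overline M^v_H(v)$ is normal;
\item for general small $\alpha$, the map $\phi_\alpha:\overline M_H^{v+\alpha}(v)\to\overline M^v_H(v)$ is a minimal resolution;
\item the singularities are rational double points, whose type is read off from the Mukai vectors of the stable factors.
\end{enumerate}

For other Mukai vectors, normality and irreducibility are known for generic polarizations (Kaledin--Lehn--Sorger \cite{KLS}, building on Mukai and Yoshioka) and for generic Bridgeland stability conditions (Bayer--Macr\`i \cite{BM1}). In the non-generic case the best general result we know is that of Arbarello and Sacc\`a \cite[Theorem 5.1]{AS}. They prove normality and irreducibility if $v^2>0$ and the stability condition lies on no totally semistable wall. These walls were classified in \cite[Theorem 5.7]{BM2}. The lack of general results on irreducibility, reducedness and normality for non-generic polarizations is pointed out in the recent paper \cite{Ca}.

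By formality \cite{BZ,BMM,Da}, the moduli spaces are locally isomorphic to quiver schemes. Crawley-Boevey \cite{CB3} proved that the \emph{reduction} of a quiver scheme is normal. The scheme itself is known to be reduced when the moment map is flat; this is due to Zhou \cite{Zh}, after \cite{CB1,GG,BS}. Zhou records the general case as unknown; see also the introduction of \cite{CB2}. The moment maps arising from non-generic polarizations need not be flat.

\subsection{New results}
We first remove the flatness hypothesis.

\begin{mainthm}\label{A}
For every finite quiver, dimension vector $a$, deformation parameter $\lambda$ and stability parameter $\theta$, the scheme $\mu_a^{-1}(\lambda)^{\theta\text{-ss}}\git\GL(a)$ is reduced, and hence normal.
\end{mainthm}

It is convenient to state the global results for Bridgeland stability. Let $\sigma=(Z,\mathcal P)$ be \emph{any} point of Bridgeland's component $\Stab^\dagger(X)$ \cite{Br}, and fix a phase $\varphi$. Put
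\[
\A=\mathcal P(\varphi),\qquad
\Lambda=\{x\in H^*(X,\Z)_{alg}: e^{-i\pi\varphi}Z(x)\in\R\},\qquad
\ell=e^{-i\pi\varphi}Z|_\Lambda .
\]
The category $\A$ is abelian of finite length, and its simple objects are the stable ones. A stable object $S$ is \emph{spherical} if $v(S)^2=-2$. For $v\in\Lambda$, let $M(v)$ be the good moduli space of objects of $\A$ of class $v$, and let $M^s(v)$ be its stable locus. We call $v$
\begin{itemize}
\item \emph{effective} if $M(v)\neq\emptyset$, where $M(0)$ is a point;
\item \emph{nef} if it is effective and $\p vx\ge0$ for all effective $x$;
\item \emph{regular} if it is nef, $v^2>0$, and no $u\in\Lambda$ has $u^2=0$ and $\p vu=1$.
\end{itemize}
These conditions depend only on $(\Lambda,\ell)$; see Section \ref{s:inputs}.

\begin{mainthm}\label{B}
Let $v$ be any effective class.
\begin{enumerate}
\item $M(v)$ is reduced, irreducible and normal.
\item There are a unique class $v_0$ and a unique direct sum $R$ of spherical stable objects (possibly zero) such that $E\mapsto E\oplus R$ is an isomorphism $M(v_0)\to M(v)$ and one of the following holds.
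\begin{enumerate}
\item[(a)] $v_0=0$. Then $M(v)$ is a reduced point.
\item[(b)] $v_0=mu$ with $m\ge1$ and $u$ primitive, nef and isotropic. Then $M(u)$ is a K3 surface with at most rational double points, $M^s(u)$ is dense in it, and $M(v)\cong\Sym^mM(u)$.
\item[(c)] $v_0$ is regular. Then $M^s(v_0)$ is dense in $M(v_0)$, and $\dim M(v)=v_0^2+2$.
\end{enumerate}
\item $M(v)$ has a resolution by a smooth projective holomorphic symplectic variety, except exactly when $v_0=kv'$ with $v'$ primitive, $v'^2>0$, $k\ge2$ and $(k,v'^2)\ne(2,2)$.
\end{enumerate}
\end{mainthm}

The proof gives a finite numerical algorithm for $v_0$. The dimension of $M(v)$ can be much larger than $v^2+2$; see Example \ref{example}.

Next we extend the ADE statement of \cite{OY} to higher dimension. For regular $v$, the set
\[
\Delta_v=\{s\in\Lambda: s^2=-2,\ \p vs=0\}
\]
is a finite simply laced root system. Its positive roots are those with $\ell(s)>0$.

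\begin{mainthm}\label{C}
Let $v$ be regular with $v^2\ge10$. The irreducible components of $\operatorname{Sing}M(v)$ which have codimension two in $M(v)$ correspond bijectively to the following data.
\begin{enumerate}
\item[(i)] The irreducible components $\Gamma$ of $\Delta_v$. The transversal singularity is the rational double point of type $\Gamma$. If $h=\sum a_is_i$ is the highest root of $\Gamma$, written in simple roots, the general point is $F\oplus\bigoplus S_i^{\oplus a_i}$, with $F$ and $S_i$ stable of classes $v-h$ and $s_i$.
\item[(ii)] The nef isotropic classes $u$ with $\p vu=2$. The transversal singularity is $A_1$. The general point is $F\oplus U$, with $F$ and $U$ stable of classes $v-u$ and $u$.
\end{enumerate}
The bound $v^2\geq 10$ is sharp.
\end{mainthm}

Finally we return to the setting of \cite{OY}.

\begin{mainthm}\label{D}
Let $H$ be any ample divisor, and let $v$ and $w$ have positive rank. Theorems \ref{B} and \ref{C} hold for the projective scheme $\overline M^w_H(v)$, with $\ell$ the rank $r$ and
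\begin{equation}\label{eq:Lambda}
\Lambda=\{x:\ r(v)\,c_1(x)H=r(x)\,c_1(v)H,\quad r(v)\p wx=r(x)\p wv\}.
\end{equation}
If $v^2\ge0$, then $\overline M^v_H(v)$ is non-empty, and $\phi_\alpha:\overline M^{v+\alpha}_H(v)\to\overline M^v_H(v)$ is surjective and birational for every sufficiently small rational $\alpha$. It is a symplectic resolution if $v$ is primitive and $\alpha$ is general.
\end{mainthm}

The theorem of \cite{OY} is the case $w=v$, $v$ primitive, $v^2=0$; the types of the double points appear in Proposition \ref{p:iso}. Compared with \cite{AS}, Theorem \ref{B} allows every $v$ and every intersection of walls, including totally semistable ones, and it identifies the resulting spaces.

Theorem \ref{B}(2) is a global analogue of Crawley-Boevey's decomposition theorem \cite{CB2}. It also parallels Saint-Donat's description of the fixed and moving parts of a linear system on a K3 surface. The two numerical obstructions to regularity are those found for a single wall in \cite{BM2}.

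\section{Quiver schemes are reduced}

Let $Q$ be a finite quiver with vertex set $I$; loops are allowed. Let $\overline Q$ be its double. For $a\in\Z_{\geq0}^I$ put $\GL(a)=\prod\GL_{a_i}$. The moment map on $\operatorname{Rep}(\overline Q,a)$ has components
\[
\mu_i=\sum_{h(b)=i}x_bx_{b^*}-\sum_{t(b)=i}x_{b^*}x_b ,
\]
where $b$ runs over the arrows of $Q$. Let $N(Q,a)=N(a)=\mu^{-1}(0)\git\GL(a)$, with $\mu^{-1}(0)$ the scheme-theoretic fibre. This scheme does not depend on the orientation of $Q$. Its closed points are the semisimple modules of dimension $a$ over the preprojective algebra.

Let $\epsilon_i$ be the coordinate vectors, and put
\[
(a,a')=2\sum_ia_ia'_i-\sum_{b\in\overline Q}a_{h(b)}a'_{t(b)}.
\]
Let $\Sigma$ be the set of dimension vectors of simple modules. Extended Dynkin quivers include the one-loop quiver, and $\delta$ denotes their minimal positive imaginary root. We use the following results.

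\begin{enumerate}
\item[(Q1)] \cite[Theorem 1.2]{CB1}. If $a\in\Sigma$, then $\mu^{-1}(0)$ is reduced and irreducible, and its general point is simple. For an extended Dynkin quiver, $m\delta\in\Sigma$ if and only if $m=1$, and $N(\delta)$ is the Kleinian singularity of the corresponding type \cite[Example 1.3]{CB2}. For the one-loop quiver it is $\C^2$.

\item[(Q2)] \cite[Theorem 8.1]{CB1}. Suppose $Q$ is connected, all $a_i>0$, all $(a,\epsilon_i)\le0$, and $a\notin\Sigma$. Then one of the following holds.
\begin{enumerate}
\item[(I)] $Q$ is extended Dynkin and $a=m\delta$ with $m\ge2$.
\item[(II)] $I=J\sqcup K$, exactly one arrow joins $J$ and $K$, and its ends $j\in J$ and $k\in K$ have $a_j=a_k=1$.
\item[(III)] $I=J\sqcup K$, exactly one arrow joins $J$ and $K$, with ends $j\in J$ and $k\in K$, and $a_j=1$. The quiver $Q|_K$ is extended Dynkin, $\delta_k=1$, and $a|_K=m\delta$ with $m\ge2$.
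\end{enumerate}

\item[(Q3)] Join a new vertex $\infty$ by one arrow to a vertex $k$ of an extended Dynkin quiver with $\delta_k=1$. For the dimension vector $\epsilon_\infty+m\delta$, the scheme $\mu^{-1}(0)$ is reduced \cite[Theorem 1.4.1]{GG}. A simple module of dimension one at $\infty$ has dimension vector $\epsilon_\infty$ \cite[Proposition 4.1, with $\lambda=0$]{CB2}.

\item[(Q4)] \cite[Theorem 1.1]{CB3}. The variety $N(a)_{red}$ is normal.
\end{enumerate}

The key point is the next lemma. For the underlying varieties it is due to Maffei and Crawley-Boevey \cite[Lemma 2.3]{CB2}. We need it for the schemes.

\begin{lem}\label{l:cancel}
If $(a,\epsilon_i)>0$, then adding the one-dimensional module at $i$ is an isomorphism of schemes $N(a-\epsilon_i)\to N(a)$.
\end{lem}

\begin{proof}
The hypothesis implies that there is no loop at $i$. Put $k=a_i$ and $W=\bigoplus\C^{a_{t(b)}}$, the sum over the arrows $b$ of $\overline Q$ with head $i$. Then $n=\dim W$ satisfies $n<2k$. With suitable signs, the arrows at $i$ assemble to maps $A:W\to\C^k$ and $B:\C^k\to W$ with $\mu_i=AB$. Put $T=BA\in\End W$, and let $y$ denote the coordinates of the remaining arrows.

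By the first and second fundamental theorems of invariant theory, $\C[A,B]^{\GL_k}$ is the quotient of $\C[T]$ by the minors of size $k+1$. By reductivity, the invariants in the ideal generated by the entries of $AB$ are the functions $\tr(\Psi AB)$, where $\Psi(A,B)\in\End\C^k$ is an equivariant polynomial map.

Apply the first fundamental theorem with one more vector and one more covector. It shows that $\Psi$ is a $\C[T]$-linear combination of the identity and the maps $AeB$, with $e\in\End W$ constant. We have $\tr(AB)=\tr T$ and $\tr(AeBAB)=\tr(eT^2)$. Therefore
\[
\bigl(\C[A,B]/(AB)\bigr)^{\GL_k}=\C[T]/I_k,
\]
where $I_k$ is generated by $\tr T$, the entries of $T^2$, and the minors of size $k+1$.

For $j\ne i$, the entries of $\mu_j$ are polynomials in $T$ and $y$ which do not depend on $k$. Using reductivity again, we get
\[
\C[N(a)]=\Bigl(\C[T,y]\big/\bigl(I_k,\ \mu_j\ (j\ne i)\bigr)\Bigr)^{\prod_{j\ne i}\GL_{a_j}} .
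\]
The same formula with $I_{k-1}$ gives $\C[N(a-\epsilon_i)]$, and the map in the statement is induced by the inclusion $I_k\subset I_{k-1}$. So it suffices to prove the following claim.

\smallskip
\emph{Let $T$ be an $n\times n$ matrix over a commutative $\Q$-algebra $P$, with $T^2=0$ and $\tr T=0$. Then $\bigwedge^kT=0$ whenever $2k>n$.}
\smallskip

We may assume $k\le n$. Let $D_j$ be the action of $T$ on $\bigwedge^jP^n$ as a derivation. It is induced by a sum of $j$ commuting operators of square zero on $(P^n)^{\otimes j}$. Hence $D_j^j=j!\bigwedge^jT$ and $D_j^{j+1}=0$. For $\xi\in\bigwedge^kP^n$ and $\eta\in\bigwedge^{n-k}P^n$ we have
\[
D_k\xi\wedge\eta+\xi\wedge D_{n-k}\eta=(\tr T)\,\xi\wedge\eta=0 .
\]
Thus $D_k^k\xi\wedge\eta=(-1)^k\xi\wedge D_{n-k}^k\eta$, and this vanishes because $k\ge n-k+1$. The wedge pairing is perfect, so $k!\bigwedge^kT=D_k^k=0$.
\end{proof}

The next lemma uses the trace computation of \cite[Lemma 5.2]{CB2}.

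\begin{lem}\label{l:bridge}
Suppose $I=J\sqcup K$, exactly one arrow $b:j\to k$ joins $J$ and $K$, with $j\in J$, and $a_j=1$. Let $Q^+$ be $Q|_K$ together with a new vertex $\infty$ and an arrow $\infty\to k$. Then, as schemes,
\[
N(Q,a)\cong N(Q|_J,a|_J)\times N(Q^+,\epsilon_\infty+a|_K).
\]
\end{lem}

\begin{proof}
The representation space of $\overline Q$ is the product of those for the doubles of $Q|_J$ and $Q^+$. We have $\sum_{i\in J}\tr\mu_i=-x_{b^*}x_b$, so the scalar $x_{b^*}x_b$ lies in the ideal of $\mu^{-1}(0)$. Hence $\mu^{-1}(0)$ is the product of the two scheme-theoretic zero fibres.

The group $\GL(a)$ embeds in $\GL(a|_J)\times\C^*\times\GL(a|_K)$, with middle component $g_j$. The larger group is generated by $\GL(a)$ and the scalars $(1,t,t)$, which act trivially. So the two groups have the same invariants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We first show that $N(a)$ is reduced, by induction on $\sum a_i$. The case $a=0$ is trivial. We may assume that all $a_i>0$. We may also assume that $Q$ is connected, since a product of reduced $\C$-schemes is reduced. By Lemma \ref{l:cancel} we may assume that all $(a,\epsilon_i)\le0$, and by (Q1) that $a\notin\Sigma$. So (Q2) applies.

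In case (I), consider the map $N(m\delta)\to N(\epsilon_\infty+m\delta)$ obtained by setting the two arrows at $\infty$ equal to zero. It is a closed immersion by reductivity. By (Q3) it is surjective and its target is reduced. Hence it is an isomorphism. (Gan and Ginzburg use the same comparison for the commuting scheme.)

In cases (II) and (III) apply Lemma \ref{l:bridge}. The first factor is reduced by induction. In case (III) the second factor is reduced by (Q3). In case (II) we have $(\epsilon_\infty+a|_K,\epsilon_\infty)=1$, so the second factor is $N(a|_K)$ by Lemma \ref{l:cancel}. It is reduced by induction.

Thus $N(a)$ is reduced, and it is normal by (Q4). For general $(\lambda,\theta)$, the completed local ring at any closed point is isomorphic to that of some $N(Q',a')$ at the origin. This is the slice theorem of \cite{CB3,BS}, stated for schemes in \cite[\S2]{Zh}. The theorem follows.
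\end{proof}

\section{Preliminaries on the moduli spaces}\label{s:inputs}

\subsection{Quoted results}
\begin{enumerate}
\item[(M1)] \cite{Br}. We have $Z=\p\Omega{\,\cdot\,}$, where the real and imaginary parts of $\Omega$ span a positive definite plane in $H^*(X,\Z)_{alg}\otimes\R$. This space has signature $(2,\rho(X))$. Moreover $Z(s)\ne0$ for every integral class $s$ with $s^2=-2$.

\item[(M2)] \cite{AHH}, \cite[Theorem 21.24]{BLM}. The good moduli space $M(v)$ exists and is a proper algebraic space. Its closed points are the polystable objects. The open subspace $M^s(v)$ is smooth and symplectic, of dimension $v^2+2$ if non-empty (Mukai, Inaba).

\item[(M3)] (Wall and chamber structure, \cite[\S9]{Br}.) Fix $v\in\Lambda$ with $\ell(v)>0$, and let $\tau$ be sufficiently close to $\sigma$. Put $\theta(x)=\operatorname{Im}(Z_\tau(x)/Z_\tau(v))$. The $\tau$-semistable objects of class $v$ and phase near $\varphi$ are the $E\in\A$ of class $v$ such that
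\begin{equation}\label{eq:king}
\theta(v(F))\le0\quad\text{for all subobjects $F\subset E$ in $\A$.}
\end{equation}
The $\sigma$-stable objects of class $v$ are $\tau$-stable. So there is a morphism $M_\tau(v)\to M(v)$, which is an isomorphism over $M^s(v)$.

\item[(M4)] \cite[Theorem 1.3, Lemma 7.2]{BM1}, \cite[Theorem 2.15]{BM2}, based on work of Mukai, Yoshioka and \cite{KLS}. Let $v\neq0$, $v^2\ge-2$, and let $\tau$ be generic for $v$. Then $M_\tau(v)$ is a non-empty, irreducible, normal, $\Q$-factorial projective variety. If $v$ is primitive and isotropic, then $Y=M_\tau(v)$ is a K3 surface, and the twisted universal family gives an equivalence $\Phi:D^b(Y,\gamma)\to D^b(X)$ for a Brauer class $\gamma$.

\item[(M5)] (Local structure, \cite[\S5]{Da}; see also \cite{AS}.) Let $E=\bigoplus_{i\in I}F_i^{\oplus a_i}$, with $a_i>0$ and $F_i$ pairwise non-isomorphic stable objects of classes $f_i$. Let $Q_E$ be the quiver with $f_i^2/2+1$ loops at $i$ and $\p{f_i}{f_j}$ edges between $i\ne j$. Then $(M(v(E)),E)$ and $(N(Q_E,a),0)$ have a common \'etale neighbourhood, over which the moduli stack and $[\mu^{-1}(0)/\GL(a)]$ become isomorphic. In particular, stable objects correspond to simple modules.
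\end{enumerate}

In (M5), the map $c:\Z^I\to\Lambda$, $\epsilon_i\mapsto f_i$, satisfies
\begin{equation}\label{eq:c}
c(a)=v(E),\qquad \p{c(b)}{c(b')}=-(b,b').
\end{equation}

\begin{prop}\label{p:local}
Every $M(v)$ is reduced and normal, and $M^s(v)$ is irreducible or empty. If the vector $a$ of a polystable object $E$ lies in $\Sigma$, then $E$ is in the closure of the stable locus.
\end{prop}

\begin{proof}
Normality follows from (M5) and Theorem \ref{A}. By (M3) and (M4), a non-empty $M^s(v)$ is open in an irreducible variety. The last statement follows from (M5) and (Q1).
\end{proof}

The same argument proves normality of every good moduli space covered by Davison's local structure theorem, for example for Kuznetsov components of cubic fourfolds. By \cite[Theorem 1.2]{BS}, the local models have symplectic singularities, so all these spaces have rational Gorenstein singularities.

We shall use the following observation three times.

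\begin{lem}\label{l:bij}
A morphism of proper normal algebraic spaces over $\C$ which is bijective on closed points is an isomorphism.
\end{lem}

\begin{proof}
It is finite and a homeomorphism, so it matches the irreducible components. In characteristic zero it has degree one on each of them. A finite birational morphism of normal spaces is an isomorphism.
\end{proof}

\subsection{Numerical facts}
By (M1), $\Lambda$ lies in a real hyperplane of signature $(1,\rho(X))$, on which $\ell$ has negative definite kernel. Put
\[
C=\{x\in\Lambda:x^2\ge0,\ \ell(x)>0\}.
\]
These are the non-zero lattice points in one half of the closed positive cone. Reflections in $(-2)$-classes preserve $C$. For $x,y\in C$ we have the Hodge index inequality:
\begin{equation}\label{eq:hodge}
\p xy\ge\sqrt{x^2y^2},\quad\text{and $\p xy=0$ only if $x,y$ are isotropic and proportional.}
\end{equation}

Every $x\in\Lambda$ with $x^2\ge-2$ and $\ell(x)>0$ is effective, by (M3) and (M4). Classes of stable objects have this form, so these $x$ generate the monoid of effective classes. Since $\ker\ell$ is negative definite, only finitely many effective classes have $\ell$ below a given bound.

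For objects of $\A$, Serre duality gives $\Ext^i=0$ unless $0\le i\le2$. So non-isomorphic stable objects $F,F'$ satisfy
\begin{equation}\label{eq:pos}
\p{v(F)}{v(F')}=\dim\Ext^1(F,F')\ge0 .
\end{equation}
This has three consequences.
\begin{itemize}
\item A spherical stable object is determined by its class.
\item The class of a non-spherical stable object is nef.
\item If $v$ is effective and $S$ is stable with $\p v{v(S)}<0$, then $S$ is spherical and is a Jordan--H\"older factor of every object of class $v$.
\end{itemize}

\section{The structure theorem}

\begin{prop}\label{p:fixed}
Let $v$ be effective, and let $S$ be stable of class $s$ with $\p vs<0$. Then $E\mapsto E\oplus S$ is an isomorphism $M(v-s)\to M(v)$.
\end{prop}

\begin{proof}
Every polystable object of class $v$ has $S$ as a summand, so the morphism is bijective. Apply Proposition \ref{p:local} and Lemma \ref{l:bij}.
\end{proof}

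It remains to study nef classes. The next lemma is a Fourier--Mukai argument in the style of Mukai.

\begin{lem}\label{l:FM}
Let $u\in C$ be primitive and isotropic, and let $F\in\A$ be stable of class $f$.
\begin{enumerate}
\item If $f=ku$, then $k=1$.
\item If $u$ is nef and $\p fu=1$, then $F$ is spherical.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\tau$ generic and close to $\sigma$, and let $Y=M_\tau(u)$ and $\Phi$ be as in (M4). The objects $U_y=\Phi(\cO_y)$ lie in $\A$ by (M3).

Suppose $F$ is not a Jordan--H\"older factor of any $U_y$. Then $\Hom(F,U_y)=\Hom(U_y,F)=0$. So $\Ext^i(\Phi^{-1}F,\cO_y)$ vanishes for $i\neq1$ and has dimension $\p fu$ for $i=1$, for every $y$. Hence $\Phi^{-1}F\cong V[1]$, with $V$ a locally free twisted sheaf of rank $\p fu$.

(1) If $k\ge2$, then $\ell(f)>\ell(u)$, so the above applies. It gives $V=0$, which is absurd.

(2) Since $u$ is nef and isotropic, every factor of $U_y$ is orthogonal to $u$. So the above applies, and $V$ has rank one. Then $\Ext^1(F,F)=H^1(Y,\cO_Y)=0$.
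\end{proof}

\begin{prop}\label{p:iso}
Let $u$ be primitive, nef and isotropic.
\begin{enumerate}
\item $M(u)$ is an irreducible surface with dense stable locus. For every point $E$, the quiver $Q_E$ is extended Dynkin and $a=\delta$. If $E$ is not stable, it is a rational double point of the corresponding type. For generic $\tau$ near $\sigma$, the K3 surface $M_\tau(u)$ is the minimal resolution.
\item Direct sum gives an isomorphism $\Sym^mM(u)\to M(mu)$ for every $m\ge1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ be polystable of class $mu$. The numbers $\p u{f_i}$ are non-negative and $\sum a_i\p u{f_i}=0$. So they all vanish, and $(a,\epsilon_i)=0$ for all $i$. A connected quiver whose form has a positive vector in its radical is extended Dynkin. Hence the connected components $Q_\nu$ of $Q_E$ are extended Dynkin, and $a=\sum m_\nu\delta_\nu$.

Let $U_\nu$ be the summand of $E$ with multiplicity vector $\delta_\nu$. Its class is isotropic and orthogonal to $u$, so it equals $k_\nu u$ by \eqref{eq:hodge}. Since $\delta_\nu\in\Sigma$, Proposition \ref{p:local} shows that $U_\nu$ is a limit of stable objects. Lemma \ref{l:FM}(1) gives $k_\nu=1$. Thus $E=\bigoplus U_\nu^{\oplus m_\nu}$ with $U_\nu\in M(u)$.

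For $m=1$ this shows that $Q_E$ is connected, that $a=\delta$, and that $M^s(u)$ is dense. So $M(u)$ is irreducible, and (M5) and (Q1) give its singularities. The map $M_\tau(u)\to M(u)$ is proper and birational, and a K3 surface contains no $(-1)$-curves. This proves (1).

For general $m$ we have shown that the map in (2) is surjective. The multiplicity vector of any summand of $E$ of class $u$ lies in the radical, so it is a non-negative integral combination of the $\delta_\nu$. As its class is $u$, it equals one $\delta_\nu$. So the map is injective. A symmetric power of a normal space is normal, and Lemma \ref{l:bij} applies.
\end{proof}

\begin{prop}\label{p:HC}
Let $v$ be nef with $v^2>0$, and suppose $v$ is not regular. Put $n=v^2/2+1$. There are a primitive nef isotropic class $u$ and a spherical stable object $S$, of class $s$, such that
\[
v=s+nu,\qquad \p su=1,
\]
and $E\mapsto E\oplus S$ is an isomorphism $M(nu)\to M(v)$.
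\end{prop}

\begin{proof}
Every isotropic $u\in\Lambda$ with $\p vu=1$ is primitive and lies in $C$. Choose one with $\ell(u)$ minimal. We claim that it is nef. Otherwise $\p ut<0$ for some effective $(-2)$-class $t$. The reflection $u'=u+\p ut t$ is isotropic and lies in $C$. We have $0<\p v{u'}\le1$, by \eqref{eq:hodge} and because $v$ is nef. Also $\ell(u')<\ell(u)$. This contradicts the choice of $u$.

Let $E$ be any polystable object of class $v$. Since $u$ is nef and $\p vu=1$, we can write $E=S\oplus E'$, where $S$ is stable, its class $s$ has $\p su=1$, and all factors of $E'$ are orthogonal to $u$. By Lemma \ref{l:FM}(2), $S$ is spherical. Put $e=v(E')=v-s$. We shall show that $e\in\Z u$; compare the root argument in \cite[\S4]{CB2}.

The lattice $L=(u^\perp\cap\Lambda)/\Z u$ is even and negative definite. Call its $(-2)$-vectors roots. Each stable factor of $E'$ maps to zero or to a root, so the image $\bar e$ of $e$ is a sum of roots.

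Let $\bar t$ be any root of $L$. Lift it to $t$ with $0\le\ell(t)<\ell(u)$. By (M1), $\ell(t)\ne0$. So $t$ and $u-t$ are both effective. As $v$ is nef and $\p vu=1$, we get $\p vt\in\{0,1\}$. The stable factors of objects of class $t$ or $u-t$ are orthogonal to the nef class $u$, so none of them is $S$. By \eqref{eq:pos} we also get $\p st\in\{0,1\}$. Therefore
\begin{equation}\label{eq:small}
|\p{\bar e}{\bar t}|\le1\quad\text{for every root $\bar t$ of $L$.}
\end{equation}

Suppose $\bar e\neq0$, and write $\bar e=r_1+\dots+r_k$ as a sum of roots with $k$ minimal. If $\p{r_1}{r_j}>0$ for some $j>1$, then $r_1+r_j$ is a root or zero, contrary to minimality. Hence $\p{\bar e}{r_1}\le-2$, contradicting \eqref{eq:small}.

So $e$ is a multiple of $u$, and computing $v^2$ gives $e=nu$. Thus $s=v-nu$ does not depend on $E$, and neither does $S$. The morphism $M(nu)\to M(v)$ is therefore bijective, and Lemma \ref{l:bij} applies.
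\end{proof}

The remaining case is close to the one treated in \cite{AS}. We give a direct proof.

\begin{prop}\label{p:reg}
If $v$ is regular, then $M^s(v)$ is dense in $M(v)$. Hence $M(v)$ is irreducible of dimension $v^2+2$.
\end{prop}

\begin{proof}
Let $E$ be polystable of class $v$. By Proposition \ref{p:local} it suffices to show that $a\in\Sigma$. Since $v$ is nef, $(a,\epsilon_i)\le0$ for all $i$.

For a partition $I=J\sqcup K$ into non-empty sets, put $v_J=c(a|_J)$ and $v_K=c(a|_K)$. If no arrow joins $J$ and $K$, then $\p{v_J}{v_K}=0$. So $v_J^2=\p v{v_J}\ge0$, and likewise $v_K^2\ge0$. Then \eqref{eq:hodge} gives $v^2=0$, which is false. Hence $Q_E$ is connected.

We now exclude the three cases of (Q2). In case (I), $v^2=0$. In case (III), the class $u=c(\delta)$ is isotropic and $\p vu=a_j\delta_k=1$. Both contradict regularity.

In case (II), $\p{v_J}{v_K}=1$. So $v_J^2=\p v{v_J}-1\ge-1$, and $v_J^2\ge0$ since $\Lambda$ is even. Likewise $v_K^2\ge0$. By \eqref{eq:hodge}, $v_J^2v_K^2\le1$, so one of the two classes is isotropic. That class has pairing $1$ with $v$, again contradicting regularity.
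\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(1) and (2)]
If $v$ is not nef, choose a $(-2)$-class $s\in\Lambda$ with $\ell(s)>0$ and $\p vs<0$, and with $\ell(s)$ minimal. Some stable factor of an object of class $s$ pairs negatively with $v$, and so is spherical. By minimality its class is $s$. Replace $v$ by $v-s$, using Proposition \ref{p:fixed}.

Only finitely many effective classes have $\ell\le\ell(v)$, so after finitely many steps $v$ is nef. If it has positive square and is not regular, replace it by $nu$ as in Proposition \ref{p:HC}. The resulting class $v_0$ is of type (a), (b) or (c). Propositions \ref{p:local}, \ref{p:iso} and \ref{p:reg} give the asserted properties.

For uniqueness, note that in each of the three cases the general point of $M(v_0)$ has no spherical factor. So $R$ is the sum of the spherical factors of the general point of $M(v)$.
\end{proof}

\section{Resolutions}

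\begin{prop}\label{p:bir}
Let $v\ne0$ be nef, and let $\theta:\Lambda\to\R$ be linear with $\theta(v)=0$. Let $M'$ be the moduli space of class $v$ for a second stability condition in $\Stab^\dagger(X)$, whose semistable objects of class $v$ are the $E\in\A$ satisfying \eqref{eq:king}. Then $M'\to M(v)$ is surjective and birational.
\end{prop}

\begin{proof}
Both spaces are proper, and they are integral by Theorem \ref{B}(1). So it suffices to show that the general fibre consists of exactly one point. This is clear if $v$ is regular.

Otherwise $v=nu$, or $v=s+nu$ as in Proposition \ref{p:HC}. The general point is then $\bigoplus U_i$ or $S\oplus\bigoplus U_i$, with $U_1,\dots,U_n$ distinct stable objects of class $u$. If $\theta(u)=0$, this polystable object satisfies \eqref{eq:king}. Every object with the same factors degenerates to it, so the fibre is one point. This covers the case $v=nu$.

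Suppose $v=s+nu$ and $\theta(u)>0$. Let $E$ have the given factors and satisfy \eqref{eq:king}. Then no $U_i$ is a subobject of $E$, so $S\subset E$. Since $\Ext^1(U_i,U_j)=0$ for $i\ne j$, we get an extension
\[
0\to S\to E\to\textstyle\bigoplus_i U_i\to0
\]
whose components in $\Ext^1(U_i,S)\cong\C$ are all non-zero. There is exactly one such $E$ up to isomorphism.

Conversely, this $E$ has socle $S$. Its non-zero subobjects have classes $s+ku$ with $k\le n$, and $\theta(s+ku)=(k-n)\theta(u)\le0$. So $E$ satisfies \eqref{eq:king}. The case $\theta(u)<0$ is the same, with subobjects and quotients interchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(3)]
Case (a) is trivial. In case (b), the Hilbert scheme of $m$ points on the minimal resolution of $M(u)$ is a symplectic resolution.

In case (c), write $v_0=kv'$ with $v'$ primitive. Take $\tau$ very general and close to $\sigma$, so that its lattice $\Lambda$ is $\Z v'$. Then $M_\tau(v_0)\to M(v_0)$ is birational. If $k=1$, the source is smooth, projective and symplectic. If $(k,v'^2)=(2,2)$, the source has the projective symplectic resolution of O'Grady and Lehn--Sorger; see \cite[\S2]{MZ} for Bridgeland stability.

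In the remaining cases we argue as in \cite{KLS}. The non-stable locus of $M_\tau(v_0)$ is the union of the images of $M_\tau(iv')\times M_\tau(jv')$, with $i+j=k$ and $i,j\geq1$. These have codimension $2ijv'^2-2\ge4$. Their general points are singular: by (M5), the transversal slice is the cone of traceless matrices of size $ijv'^2$ and rank at most one. So $M_\tau(v_0)$ is a singular projective symplectic variety. It is $\Q$-factorial by (M4), and terminal because its singular locus has codimension at least four \cite{Na1}.

A smooth projective symplectic variety birational to $M_\tau(v_0)$ would be connected to it by flops \cite{Ka}. But flops of projective symplectic varieties preserve smoothness \cite{Na2}. So no such variety exists.
\end{proof}

\section{Singularities in codimension two}

We prove Theorem \ref{C}. Let $v$ be regular with $v^2\ge10$. The lattice $v^\perp\cap\Lambda$ is negative definite, so $\Delta_v$ is a finite simply laced root system. A positive root is effective, and the stable factors of an object of that class are orthogonal to the nef class $v$. Their classes are therefore positive roots. In particular, every simple root is the class of a stable object.

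Stratify $M(v)$ by the classes and multiplicities $(f_i,a_i)$ of the stable factors. There are finitely many strata. Each is the finite-to-one image of an open subset of $\prod M^s(f_i)$. So it is irreducible of dimension $2\sum g_i$, where $g_i=f_i^2/2+1$. By Proposition \ref{p:reg}, every stratum other than $M^s(v)$ has codimension at least two.

\subsection*{Step 1: the transversal singularity}
This step follows the analysis of isotropic decompositions in \cite{BS}. Let $E$ lie in a stratum of codimension two, so that $2\sum g_i=v^2$. If $g_i>0$, then $a_i=1$. Otherwise, replacing the copies of $F_i$ by distinct stable objects would give a larger non-stable stratum.

Let $Q'$ be $Q_E$ without its loops, and let $(\ ,\ )'$ be its form. The loops act by scalars, so
\[
N(Q_E,a)=N(Q',a)\times\C^{v^2},\qquad (a,a)'=-v^2+2\sum g_i=0 .
\]
By the proof of Proposition \ref{p:reg}, $a$ is the dimension vector of a simple module for $Q_E$, hence also for $Q'$. It is not a coordinate vector, so Lemma \ref{l:cancel} gives $(a,\epsilon_i)'\le0$ for all $i$. As $(a,a)'=0$, these numbers all vanish. Thus $Q'$ is extended Dynkin without loops, and $a=\delta$ by (Q1).

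So $M(v)$ has a transversal rational double point of type $Q'$ along the stratum. The components in Theorem \ref{C} are therefore exactly the closures of the strata of codimension two.

\subsection*{Step 2: every such stratum is of type (i) or (ii)}
Since $\sum g_i>0$, some factor is non-spherical.

Suppose there is exactly one. It has multiplicity one, so it is an extending vertex of $Q'$. The classes $s_i$ of the other factors satisfy $\p v{s_i}=-(\delta,\epsilon_i)'=0$. They form a connected Dynkin diagram with highest root $\sum a_is_i$. Any other stable class $t\in\Delta_v$ pairs non-negatively with every factor of $E$, and to zero with $v$. Hence it is orthogonal to all $s_i$. It follows that the $s_i$ are the simple roots of an irreducible component of $\Delta_v$. This is type (i).

Now suppose there are at least two non-spherical factors. Let $f,f'$ be the classes of two of them. The number $\p f{f'}$ counts edges of $Q'$, so it is $0$, $1$ or $2$.

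If it is $1$, then one of the classes is isotropic by \eqref{eq:hodge}. That class is nef and primitive, so the other factor is spherical by Lemma \ref{l:FM}(2). This is a contradiction.

If it is $2$, then $Q'$ has type $\tilde A_1$ and $v=f+f'$. We have $f^2f'^2\le4$ and $f^2+f'^2=v^2-4\ge6$, so one of the classes is isotropic. This is type (ii).

Otherwise the non-spherical factors are pairwise orthogonal. By \eqref{eq:hodge} and Lemma \ref{l:FM}(1), they all have the same isotropic class. So they have the same neighbours in $Q'$, and their number is $\sum g_i=v^2/2\ge5$. This is impossible, since a vertex of an extended Dynkin diagram has at most four neighbours.

\subsection*{Step 3: all the listed strata occur}
By Propositions \ref{p:iso} and \ref{p:reg}, it suffices to show that $f=v-h$, respectively $f=v-u$, is regular. In (ii), the class $u$ is primitive because $v$ is regular. In both cases $f^2>0$ and $\p vf>0$, so $f\in C$.

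\emph{Type (i).} Suppose $\p ft<0$ for a spherical stable class $t$. Put $b=\p vt\ge0$ and $d=\p ht\ge b+1$. The highest root has $\p ht\le0$ for every positive root $t$, so $b\ge1$. Since $f-t$ is effective, $b\le\p vf=v^2$. The class $z=t+h$ has $z^2=2d-4\ge2b-2\ge0$ and $\p vz=b$. So \eqref{eq:hodge} gives $b^2\ge v^2z^2$.

If $b=1$, then $z^2=0$, contradicting regularity of $v$. If $b\ge2$, then
\[
b^2\ge v^2(2b-2)\ge v^2b\ge b^2 .
\]
This forces $v^2=b=2$, which is false. Hence $f$ is nef.

If $f$ is not regular, write $f=s+nu'$ as in Proposition \ref{p:HC}. Here $n=v^2/2\ge5$. We have
\[
2n=\p vf=\p vs+n\p v{u'},\qquad \p vs\ge0,\qquad\p v{u'}\ge2 .
\]
So $s\in\Delta_v$. Then $n-2=\p fs=-\p hs\le2$, since $h$ and $s$ are roots of a negative definite lattice. This contradicts $n\ge5$.

\emph{Type (ii).} Suppose $\p ft<0$ for a spherical stable class $t$. Put $b=\p vt\ge0$ and $d=\p ut\ge b+1$. The vectors $v,u,t$ are linearly dependent or span a space of signature $(1,2)$, so their Gram determinant is non-negative. But this determinant is
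\[
8+4bd-v^2d^2\le8-4d-6d^2<0 .
\]
Hence $f$ is nef.

If $f$ is not regular, write $f=s+nu'$ as in Proposition \ref{p:HC}. Now $n=v^2/2-1$, and again $2n=\p vf=\p vs+n\p v{u'}$. So $\p v{u'}=2$, and $\p u{u'}=\p v{u'}-\p f{u'}=1$. A stable object of class $u'$ exists by Proposition \ref{p:iso}, and it is not spherical. This contradicts Lemma \ref{l:FM}(2).

Different data give different strata, so the correspondence is a bijection.

\subsection*{Sharpness}
Take $v=2v'$ with $v'^2=2$, and $\sigma$ very general. Then $v$ is regular, $v^2=8$, and $\Lambda=\Z v'$ has no data of type (i) or (ii). Yet O'Grady's ten-dimensional space $M(v)$ is singular along the eight-dimensional image of $\Sym^2M(v')$. \qed

\section{Twisted Gieseker stability}

\begin{proof}[Proof of Theorem \ref{D}]
Put $\beta=c_1(w)/r(w)-NH$ and $d(x)=(c_1(x)-r(x)\beta)H$, where the integer $N$ is so large that $d(v)>0$. Then $\beta$-twisted and $w$-twisted semistability coincide. For $t\gg0$, let $\sigma_t\in\Stab^\dagger(X)$ be the standard stability condition with
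\[
Z_t(x)=\p{e^{\beta+itH}}x=\p{e^\beta}x+\tfrac12t^2H^2\,r(x)+it\,d(x).
\]
We use the large volume theorem (\cite[Proposition 14.2]{Br}; for its uniform version see \cite{LQ} and \cite[\S2]{MYY}). It says that for a fixed class $x$ with $r(x)>0$ and $d(x)>0$, and all $t\gg0$, the $\sigma_t$-semistable objects of class $x$ and phase in $(0,1)$ are exactly the $\beta$-twisted semistable sheaves of class $x$. The two moduli stacks are then the same open substack of the stack of complexes, so their good moduli spaces agree.

Choose $t$ with $t^2\notin\Q$. The equation $\operatorname{Im}(Z_t(x)\overline{Z_t(v)})=0$ then splits into two rational equations. They say that
\[
\bigl(r(x),\,d(x),\,\p{e^\beta}x\bigr)\quad\text{is proportional to}\quad\bigl(r(v),\,d(v),\,\p{e^\beta}v\bigr).
\]
The functional $\p w{\,\cdot\,}$ is a linear combination of these three, with non-zero coefficient on the last. So $\Lambda$ is given by \eqref{eq:Lambda}, and $\ell$ is a positive multiple of $r$.

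In particular, the finite set of effective classes of rank at most $r(v)$ does not depend on $t$. Take $t$ large enough for all of them and for $v$. Then Theorems \ref{B} and \ref{C} become statements about $w$-twisted semistable sheaves.

Now let $w=v$ and $v^2\ge0$. Then $v$ is effective. By \eqref{eq:Lambda}, every effective $x$ satisfies $\p vx=r(x)v^2/r(v)\ge0$, so $v$ is nef. By the chamber structure of \cite{MW}, for small $\alpha$ the $(v+\alpha)$-twisted semistable sheaves of class $v$ are given by \eqref{eq:king} with
\[
\theta(x)=-\Bigl\langle\alpha,\ x-\frac{r(x)}{r(v)}v\Bigr\rangle .
\]
By the first part of the proof, $\overline M_H^{v+\alpha}(v)$ is also a Bridgeland moduli space. So Proposition \ref{p:bir} shows that $\phi_\alpha$ is surjective and birational. If $v$ is primitive and $\alpha$ is general, all semistable sheaves are stable, so the source is smooth and symplectic.
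\end{proof}

\begin{ex}\label{example}
Let $\operatorname{Pic}X=\Z H\oplus\Z D$, with $H$ ample, $H^2=4$, $HD=0$ and $D^2=-4$. Such a surface exists by the surjectivity of the period map, since this lattice has no $(-2)$-vectors. We use ordinary Gieseker stability.

The line bundles $\cO(\pm D)$ have the same Hilbert polynomial. Their classes $s_\pm=(1,\pm D,-1)$ satisfy $\p{s_+}{s_-}=6$. The vector
\[
v=s_-+6s_+=(7,5D,-7)
\]
is primitive with $v^2=-2$, so for a generic polarization its moduli space is a point.

For the polarization $H$, we have $\p{s_-+ks_+}{s_+}=6-2k$. So Proposition \ref{p:fixed} removes three copies of $\cO(D)$ and leaves
\[
v_0=s_-+3s_+=2(2,D,-2),\qquad v_0^2=16 .
\]
This class pairs non-negatively with $s_\pm$, so it is nef by \eqref{eq:pos}. It is regular because it is divisible by $2$. Hence $\overline M_H(v)$ is an irreducible normal projective variety of dimension $18$ with no stable points. By Theorem \ref{B}(3) it has no projective symplectic resolution.
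\end{ex}

\end{document}
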